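\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{exa}{Example}[section]
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\Q{\mathcal Q}
\def\id{\mathrm{id}}

\title[Realization of stationary harmonic functions]{Realization of stationary harmonic functions as limits of Ginzburg-Landau vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stationary harmonic functions, Ginzburg-Landau equation, limiting vorticities, point vortices, quadratic differentials}

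\begin{document}

\begin{abstract}
By results of Sandier and Serfaty and of Rodiac, the vorticity of solutions of the planar Ginzburg-Landau equation with a diverging number of vortices converges, under a natural energy bound, to the Laplacian of a stationary harmonic function, and this measure is carried by curves. We prove the converse. In a simply connected domain, every stationary harmonic function in $H^1$ whose Laplacian is a finite measure arises in this way, whatever the signs of the measure and the branching of its support. The number of vortices can be of any order $1\ll N_\e\le \e^{-1/6}$. We also characterize the limits of equilibria of point vortices of degrees $\pm1$. For these equilibria we find a further necessary condition in multiply connected domains, which applies when opposite vortices do not cancel in the limit.
\end{abstract}

\maketitle

\section{Introduction and main results}

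Stationary harmonic functions describe large collections of planar vortices at rest. Let $\Omega$ be an open subset of $\R^2=\C$.

\begin{definition}
A real function $h\in H^1_{loc}(\Omega)$ is \emph{stationary harmonic} if
\[
\omega_h:=(\partial_xh-i\partial_yh)^2\quad\text{is holomorphic in }\Omega .
\]
We call $h$ \emph{admissible} if, in addition, $\mu=\Delta h$ is a signed Radon measure in $\Omega$. We denote by $\mu^+$ and $\mu^-$ the positive and negative parts of $\mu$.
\end{definition}

Consider the Ginzburg-Landau equation without magnetic field,
\begin{equation}\label{GL}
-\Delta u=\frac{u}{\e^2}(1-|u|^2),\qquad u:\Omega\to\C .
\end{equation}
The energy and the current of $u$ are
\[
E_\e(u)=\int_\Omega\frac12|\nabla u|^2+\frac1{4\e^2}(1-|u|^2)^2,\qquad j(u)=\langle iu,\nabla u\rangle ,
\]
where $\langle\cdot,\cdot\rangle$ is the real inner product of $\C$.

Sandier and Serfaty \cite{SS03,SS07} studied solutions whose number of vortices is of order $N_\e\to\infty$. They proved that, if the limit of $j(u_\e)/N_\e$ is in $L^2$, then it equals $\nabla^\perp h$ with $h$ admissible. Rodiac \cite{R16} then described all admissible functions locally. The support of $\mu$ is a union of analytic arcs, which may end or meet at the zeros of $\omega_h$, and $\mu$ may change sign.

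These are necessary conditions, and they do not tell which admissible functions occur. Even the existence of solutions of \eqref{GL} whose vortices accumulate on a curve is stated as an open problem in \cite[Section 1.3]{R25}. Our main result is that all admissible functions occur.

\begin{thm}\label{thmGL}
Let $\Omega$ be a smooth bounded simply connected domain, and let $h\in H^1(\Omega)$ be admissible with $|\mu|(\Omega)<\infty$. Let $N_\e\to\infty$ with $N_\e\le\e^{-1/6}$. Then for all small $\e$ there is a solution $u_\e\in C^\infty(\overline\Omega)$ of \eqref{GL}, with $|u_\e|\le1$ and with finitely many zeros $a_i$ in $\Omega$, of degrees $d_i=\pm1$, such that as $\e\to0$:
\begin{itemize}
\item[1)] $j(u_\e)/N_\e\to\nabla^\perp h$ in $L^q(\Omega)$ for every $q<2$;
\item[2)] $\displaystyle\frac{2\pi}{N_\e}\sum_{d_i=1}\delta_{a_i}\rightharpoonup\mu^+$ and $\displaystyle\frac{2\pi}{N_\e}\sum_{d_i=-1}\delta_{a_i}\rightharpoonup\mu^-$ in $C(\overline\Omega)^*$;
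\item[3)] $\displaystyle E_\e(u_\e)=\frac{N_\e^2}2\int_\Omega|\nabla h|^2+\frac{N_\e|\log\e|}2\,|\mu|(\Omega)+o\big(N_\e^2+N_\e|\log\e|\big)$.
\end{itemize}
\end{thm}

Taking $N_\e=|\log\e|$ and using \cite[Theorem 3]{SS03} for the opposite inclusion, we obtain a complete list of the mean-field limits.

\begin{corollary}
Let $\Omega$ be as above. Consider all sequences of solutions of \eqref{GL} with $\e\to0$, $|u_\e|\le1$ and $E_\e(u_\e)=O(|\log\e|^2)$. The weak limits of $j(u_\e)/|\log\e|$ are exactly the fields $\nabla^\perp h$, where $h\in H^1(\Omega)$ is stationary harmonic and $\Delta h$ is a finite measure.
\end{corollary}

\textbf{Remark:} As in \cite{SS07,R16,R25}, no boundary condition is prescribed. The boundary values of $u_\e$ come out of the construction. The theorem of \cite{SS07} assumes $E_\e\le C\e^{-\beta}$ with $\beta<1/3$, which forces $N_\e\ll\e^{-1/6}$ when $h$ is not constant. Theorem \ref{thmGL} therefore covers its whole range. We do not treat limits outside $H^1$, such as those with atoms, nor the model with magnetic field.

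\medskip

The proof goes through the same question for point vortices.

\begin{definition}
A \emph{configuration} in $\Omega$ is a meromorphic function $\phi$ with only simple zeros and poles. These are its \emph{vortices} $a_i$. Their degrees are $d_i=1$ at a zero and $d_i=-1$ at a pole. Writing $\phi=(z-a_i)^{d_i}e^{g_i}$ near $a_i$, we call $g_i'(a_i)$ the \emph{force} at $a_i$. An \emph{equilibrium} is a configuration in which all the forces vanish.
\end{definition}

If $\phi=e^{g}\prod_k(z-a_k)^{d_k}$, the equilibrium equations are
\begin{equation}\label{PV}
\sum_{k\neq i}\frac{d_k}{a_i-a_k}+g'(a_i)=0\quad\text{for all }i .
\end{equation}
They describe point vortices at rest in a flow whose other sources lie outside $\Omega$.

\begin{thm}\label{thmPV}
Let $\Omega$ be a smooth bounded simply connected domain. A function $h\in L^1_{loc}(\Omega)$ is admissible if and only if there are equilibria $\phi_N$ in $\Omega$, with $O(N)$ vortices in each compact set, such that
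\begin{equation}\label{conv1}
\frac1N\log|\phi_N|\to h\quad\text{in }L^1_{loc}(\Omega)\text{ as }N\to\infty .
\end{equation}
In this case the equilibria can be chosen without cancellation, that is,
\begin{equation}\label{conv2}
\frac{2\pi}N\sum_{d_i=1}\delta_{a_i}\rightharpoonup\mu^+,\qquad \frac{2\pi}N\sum_{d_i=-1}\delta_{a_i}\rightharpoonup\mu^-\qquad\text{in }C_c(\Omega)^* .
\end{equation}
\end{thm}

Simple connectedness cannot be dropped from this statement. In other domains the discrete system imposes a condition which stationary harmonicity does not detect.

\begin{thm}\label{thmObs}
Let $\Omega$ be any open set and let $\phi_N$ be equilibria satisfying \eqref{conv1} and \eqref{conv2}. Let $\gamma\subset\supp\mu^+$ and $\gamma'\subset\Omega\setminus\supp\mu$ be smooth Jordan curves, homologous in $\Omega$, on which $\omega_h$ and $\omega_h'$ do not vanish. If $\max_{\gamma'}h<\min_\gamma h$, then
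\begin{equation}\label{hidden}
\oint_\gamma\frac{dz}{\sqrt{\omega_h}}=0 .
\end{equation}
\end{thm}

\begin{exa}
Write $z=\cosh\zeta$ with $X=\re\zeta>0$, and let $\Omega=\{1<X<5\}$. The function $h=X-|X-3|+|X-4|$ is admissible, with $\omega_h=1/(z^2-1)$, and $\mu$ is carried by two confocal ellipses. Take $\gamma=\{X=4\}$ and $\gamma'=\{X=3/2\}$. Then $h=3$ on $\gamma$, $h=5/2$ on $\gamma'$, and the integral in \eqref{hidden} equals $\pm\pi i$. Hence no equilibria satisfy \eqref{conv1} and \eqref{conv2}.
\end{exa}

Section 2 discusses earlier work and proves that limits of equilibria are admissible. Section 3 reduces Theorems \ref{thmGL} and \ref{thmPV} to the case where $\omega_h$ has simple zeros. The equilibria are built in Sections 4 and 5, and the solutions of \eqref{GL} in Section 6. Theorem \ref{thmObs} is proved in Section 7. The Appendix contains what we need about the Airy functions and the vortex of degree one.

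\section{Physical background and earlier work}

\subsection{Connections to Ginzburg-Landau vortices}

When the number of vortices stays bounded, their limiting positions are critical for the renormalized energy of Bethuel, Brezis and H\'elein \cite{BBH}. This condition has the form \eqref{PV}. Conversely, nondegenerate critical points with degrees $\pm1$ produce solutions; see Pacard and Rivi\`ere \cite{PR} and del Pino, Kowalczyk and Musso \cite{DKM}. Section 6 follows the Lyapunov-Schmidt strategy of \cite{DKM}, with estimates that allow the number of vortices to be a power of $1/\e$.

For the model with magnetic field, the converse of the theorem of Sandier and Serfaty is asked for by Contreras and Serfaty \cite{CS}. They, and later Contreras and Jerrard \cite{CJ}, realize by local minimization the uniform densities given by an obstacle problem. Aydi \cite{Ay} obtains vorticities on lines and circles. Our construction uses neither minimization over the positions of the vortices nor symmetry.

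\subsection{Connections to systems of point vortices}

Limits of stationary systems of point vortices of both signs are studied in \cite[Section 2.3]{R16} and by Peszek and Rodiac \cite{PeR}, who derive necessary conditions. Explicit equilibria are given by the roots of special polynomials \cite{Cl}. In a quadratic trap, regular polygons converge to a circular equilibrium; see Garc\'ia-Azpeitia and Hudson \cite{GH}.

For charges of one sign, Stieltjes observed that the zeros of a solution of a second order linear equation are in equilibrium. Mart\'inez-Finkelshtein and Rakhmanov \cite{MR} developed this into a theory of positive critical measures and quadratic differentials. Stieltjes' observation is the starting point of Section 4. The next proof adapts to two signs the usual argument of that theory. It shows that for degrees $\pm1$ the hypothesis $h\in H^1_{loc}$ is automatic.

\begin{proposition}\label{nec}
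Let $\phi_N$ be equilibria in an open set $\Omega$, with $O(N)$ vortices in each compact set, which satisfy \eqref{conv1}. Then $h$ is admissible. Moreover, in every disc $B\Subset\Omega$,
\begin{equation}\label{Q0}
\frac{\phi_N''}{\phi_N}=Q_N+\sum_{a_i\in B,\ d_i=-1}\frac2{(z-a_i)^2},
\end{equation}
where $Q_N$ is holomorphic and $Q_N/N^2\to\omega_h$ locally uniformly in $B$.
\end{proposition}

\begin{proof}
The Laplacians of $N^{-1}\log|\phi_N|$ are locally bounded measures. Hence $\Delta h$ is a Radon measure, and \eqref{conv1} holds in $W^{1,3/2}_{loc}$. With $w=\phi_N'/\phi_N$, this gives $w^2/N^2\to\omega_h$ in $L^{3/4}(B)$.

Since the forces vanish, $w^2-\sum_{a_i\in B}(z-a_i)^{-2}$ is holomorphic in $B$. Also
\[
\int_B\Big|\frac1{N^2}\sum_{a_i\in B}\frac1{(z-a_i)^{2}}\Big|^{3/4}\le N^{-3/2}\sum_{a_i\in B}\int_B|z-a_i|^{-3/2}\le CN^{-1/2}.
\]
So $\omega_h$ is a limit in $L^{3/4}(B)$ of holomorphic functions. As $|g|^{3/4}$ is subharmonic for holomorphic $g$, the convergence is locally uniform. Thus $\omega_h$ is holomorphic, and $\nabla h\in L^\infty_{loc}$.

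Finally, $w-\sum_{a_i\in B}d_i/(z-a_i)$ is holomorphic and is $O(N)$ in $L^1(B)$. Its derivative is therefore locally $O(N)$. Now \eqref{Q0} follows from $\phi_N''/\phi_N=w'+w^2$.
\end{proof}

\section{First step: reduction to simple zeros of $\omega_h$}

If $h$ is constant we can take $\phi_N=e^{Nh}$ and $u_\e=1$. We assume from now on that it is not, and we write $\Gamma=\supp\mu$. The main results of \cite{R16} can be stated together as follows.

\begin{thm}[Rodiac \cite{R16}]\label{structure}
Let $h$ be admissible, let $m\ge0$ be the order of vanishing of $\omega_h$ at $z_0$, and let $\kappa=1+m/2$. There is a holomorphic coordinate $\xi$ centered at $z_0$ in which
\[
\omega_h\,dz^2=\xi^m d\xi^2,\qquad h=h(z_0)+\theta X_0,\qquad X_0:=\kappa^{-1}|\re\xi^\kappa| .
\]
Here $\theta=\pm1$ is constant on each of the $m+2$ sectors which form $\{X_0>0\}$.
\end{thm}

Thus $\Gamma$ consists locally of the rays between sectors of equal sign, and $|\mu|$ is the length element $2|\omega_h|^{1/2}|dz|$ on $\Gamma$. We say that $h$ is \emph{simple} if all the zeros of $\omega_h$ are simple.

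We shall use the measurable Riemann mapping theorem in the following form \cite[Chapter V]{Ah}. If $\nu$ is supported in a fixed disc and $\|\nu\|_\infty$ is small, there is a quasiconformal homeomorphism $\Lambda$ of $\C$ with
\begin{equation}\label{MRMT}
\partial_{\bar z}\Lambda=\nu\,\partial_z\Lambda,\qquad|\Lambda-\id|\le C\|\nu\|_\infty .
\end{equation}
It is a smooth diffeomorphism where $\nu$ is smooth. Every local $C^1$ solution of the same equation is a holomorphic function of $\Lambda$.

The next lemma detaches a simple zero from a multiple one by inserting a short arc in the level set of $h$. This is a Whitehead move in the sense of \cite{HM}.

\begin{lemma}\label{split}
Let $D'\Subset D$ be Jordan domains, let $h$ be admissible near $\overline D$, and assume that $\omega_h$ has a multiple zero in $D$. Then for small $t>0$ there are admissible functions $h_t$ in $D'$ such that $h_t\to h$ in $H^1(D')$ and $|\Delta h_t|\rightharpoonup|\mu|$ in $C_c(D')^*$ as $t\to0$. The sum of $(\text{order}-1)$ over the zeros of $\omega_{h_t}$ in $D'$ is smaller than the same sum for $\omega_h$ in $D$.
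\end{lemma}

\begin{proof}
Let $z_0$ be a zero of order $m\ge2$, and assume $h(z_0)=0$. We use the coordinate $\xi$ of Theorem \ref{structure} on a small disc $\{|\xi|\le4r_0\}\subset D$.

1) \emph{A local model.} Let $\omega_t=\xi^{m-1}(\xi-t)$. The form $\sqrt{\omega_t}\,d\xi$ is imaginary along $[0,t]$. Hence $X_t=|\re\int_0^\xi\sqrt{\omega_t}|$ is single-valued, subharmonic, and zero on $[0,t]$. For $|\xi|>t$ we expand $(1-t/\xi)^{1/2}$ and get, up to a sign and an imaginary constant,
\[
\int_0^\xi\sqrt{\omega_t}=\kappa^{-1}\xi^\kappa A(t/\xi)+b\,t^\kappa\log(\xi/t).
\]
Here $A$ is holomorphic in the unit disc, $A(0)=1$, and $b$ is real. If $m$ is even, the constant of integration is included in $A$. If $m$ is odd, then $b=0$, and the constant is imaginary because $X_t$ is single-valued. Set
\[
\Psi_t(\xi)=\xi\Big(A(t/\xi)+\kappa b\,(t/\xi)^\kappa\log|\xi/t|\Big)^{1/\kappa}.
\]
On compact subsets of $\C\setminus\{0\}$ we have $\Psi_t\to\id$ in $C^1$, and
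\begin{equation}\label{Psi}
X_t=X_0\circ\Psi_t,\qquad\sqrt{\omega_t}\,d\xi=\Psi_t^*(\xi^{m/2}d\xi)+ib\,t^\kappa\,d\arg\xi .
\end{equation}

In particular the set $\{X_t=0\}$ crosses the annulus $\{r_0\le|\xi|\le3r_0\}$ along exactly $m+2$ arcs. It contains no loop, by the maximum principle. Its only vertices are $0$, of valence $m+1$, and $t$, of valence $3$, and they are joined by $[0,t]$. So in $\{|\xi|\le3r_0\}$ it is a single tree with $m+2$ outgoing branches. It cuts this disc into $m+2$ regions, one for each sector of $\{X_0>0\}$. Let $\theta_t$ be equal, in each region, to the value of $\theta$ in the corresponding sector.

2) \emph{Gluing.} Modify $\Psi_t$ by a cut-off in $\{2r_0\le|\xi|\le3r_0\}$, so that it extends by the identity outside this annulus. Define
\[
\tilde h_t=\theta_tX_t\ \text{ in }\{|\xi|<2r_0\},\qquad\tilde h_t=h\circ\Psi_t\ \text{ outside }\{|\xi|\le r_0\}.
\]
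The two definitions agree by \eqref{Psi}.

If $m$ is even, choose a thin strip which joins the disc to the exterior of $\overline D$ and whose closure avoids the zeros of $\omega_h$. Extend $\xi/|\xi|$ from $\{0<|\xi|\le3r_0\}$ to a smooth circle-valued map on $\overline D\setminus\{z_0\}$ which is constant outside the union of $\{|\xi|<4r_0\}$ and the strip. Let $\beta$ be the differential of its argument. On that union we use the branch of $\sqrt{\omega_h}\,dz$ which continues $\xi^{m/2}d\xi$. If $m$ is odd let $\beta=0$. By \eqref{Psi}, the formulas
\[
\sigma_t=\sqrt{\omega_t}\,d\xi\ \text{ in }\{|\xi|<2r_0\},\qquad\sigma_t=\Psi_t^*(\sqrt{\omega_h}\,dz)+ib\,t^\kappa\beta\ \text{ outside }\{|\xi|\le r_0\}
\]
define, up to sign, a closed form in $D$ with $\re\sigma_t=\pm d\tilde h_t$.

This form is proportional to $dz+\nu_td\bar z$, where $\nu_t$ is smooth in $D$, vanishes near the zeros of $\sigma_t$, and tends to $0$ uniformly. Extend $\nu_t$ by zero, let $\Lambda_t$ be given by \eqref{MRMT}, and set $h_t=\tilde h_t\circ\Lambda_t^{-1}$. The image of $\sigma_t$ under $\Lambda_t$ is closed and of type $(1,0)$, hence holomorphic. Its real part is $\pm dh_t$, so its square is $\omega_{h_t}dz^2$. Thus $h_t$ has everywhere the local form of Theorem \ref{structure}, and is admissible. The zero $z_0$ has been replaced by zeros of orders $m-1$ and $1$. The other orders are unchanged.

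3) \emph{Convergence.} We have $h_t\to h$ uniformly. Away from the zeros of $\omega_h$ the primitives of $\sqrt{\omega_{h_t}}$ converge too. So $\omega_{h_t}\to\omega_h$ locally uniformly in $D$. Since $|\nabla h_t|^2=|\omega_{h_t}|$, the convergence holds in $H^1(D')$.

The measure $|\Delta h_t|$ is the image under $\Lambda_t$ of $2|\sigma_t|$, restricted to the arcs where $\tilde h_t$ is not differentiable. Outside any fixed disc $\{|\xi|<\eta\}$ these arcs are $\Psi_t^{-1}(\Gamma)$, and $\sigma_t$ converges uniformly. Inside it their mass is at most $\Delta X_t(\{|\xi|<\eta\})\le C(\eta+t)^\kappa$. Hence $|\Delta h_t|\rightharpoonup|\mu|$.
\end{proof}

\begin{proposition}\label{density}
Let $\Omega$ be smooth, bounded and simply connected, and let $h$ be admissible in $\Omega$. There are simple admissible functions $h_k$, each defined in a simply connected neighborhood of $\overline\Omega$, such that $h_k\to h$ in $H^1_{loc}(\Omega)$, $(\Delta h_k)^\pm\rightharpoonup\mu^\pm$ in $C_c(\Omega)^*$, and
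\[
\limsup_k\int_\Omega|\nabla h_k|^2\le\int_\Omega|\nabla h|^2,\qquad\limsup_k|\Delta h_k|(\overline\Omega)\le|\mu|(\Omega).
\]
\end{proposition}

\begin{proof}
For large $k$ the set $\Omega_k=\{\dist(\cdot,\Omega)<1/k\}$ is simply connected. Let $\Phi_k:\Omega_k\to\Omega$ be the conformal map which fixes a given point and has positive derivative there. By Carath\'eodory's kernel theorem, $\Phi_k\to\id$ locally uniformly in $\Omega$. Admissibility, the Dirichlet energy and the total mass of the Laplacian are conformally invariant. So $h\circ\Phi_k$ has all the required properties except simplicity. Apply Lemma \ref{split} finitely many times, on a decreasing sequence of neighborhoods of $\overline\Omega$.
\end{proof}

\section{Second step: vortices near the support of $\mu$}

In Sections 4, 5 and 6, $h$ is a fixed simple admissible function in a simply connected neighborhood of $\overline\Omega$, and $N$ is a large real number. Constants may depend on $h$ but not on $N$. We write $p=\partial_xh-i\partial_yh$. By Theorem \ref{structure} every simple zero of $\omega_h$ lies on $\Gamma$. Hence $p$ is holomorphic and has no zero outside $\Gamma$.

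\medskip

\textbf{Idea of the construction:} Near each component of $\Gamma$ the measure has one sign $s$. There we look for $\phi=y^s$, where $y$ solves a linear equation $y''=Qy$. The forces then vanish exactly, and they still vanish after any conformal change of variable. In Section 5 we choose these changes of variable so that the pieces, whatever their signs, fit together up to an arbitrary power of $1/N$. The whole construction carries one parameter for each vortex, which controls the force on that vortex. These parameters absorb the remaining error, and later the error due to $\e$.

\subsection{Notation}

For an open set $A$, the statement ``$g=O(\eta)$ in $A$'' means that on each compact subset of $A$, for $N$ large, $g$ is holomorphic and bounded by $C\eta$. The derivatives of $g$ then satisfy the same bound.

\begin{lemma}\label{cousin}
Let $A$, $B$ be open sets and $D\Subset A\cup B$. If $g=O(\eta)$ in $A\cap B$, then $g=g_A-g_B$ with $g_A=O(\eta)$ in $A\cap D$ and $g_B=O(\eta)$ in $B\cap D$. The functions $g_A$, $g_B$ depend linearly on $g$.
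\end{lemma}

\begin{proof}
Let $\chi\in C^\infty(A\cup B)$ be equal to $1$ near $A\setminus B$ and to $0$ near $B\setminus A$. Put $k=\frac1{\pi z}*(\mathbf 1_D\,g\,\partial_{\bar z}\chi)$, $g_A=(1-\chi)g+k$ and $g_B=-\chi g+k$.
\end{proof}

For a locally injective holomorphic map $\Phi$ and a function $y$ we write from now on
\[
\Phi^*y=(y\circ\Phi)\,(\Phi')^{-1/2}.
\]
This operation is compatible with composition. If $y''-Qy=g$, then $\tilde y=\Phi^*y$ solves
\begin{equation}\label{liouville}
\tilde y''-\tilde Q\tilde y=(g\circ\Phi)(\Phi')^{3/2},\qquad\tilde Q=(Q\circ\Phi)(\Phi')^2-\tfrac12\{\Phi,z\},
\end{equation}
where $\{\Phi,z\}$ is the Schwarzian derivative. The force at a simple zero of $y$ is $y''/(2y')$. By \eqref{liouville},
\begin{equation}\label{forcerule}
\text{force of }\Phi^*y\text{ at }a\ =\ \Phi'(a)\cdot\big(\text{force of }y\text{ at }\Phi(a)\big).
\end{equation}

\subsection{An exact equilibrium near $\Gamma$}

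Near any point of $\Gamma$, the measure $\mu$ has a constant sign $s=\pm1$, and $h$ takes a constant value $h_\Gamma$ on $\Gamma$. Put $H=s(h-h_\Gamma)$. By Theorem \ref{structure} there is a coordinate $\xi$ in which $\omega_hdz^2=P(\xi)d\xi^2$ and $H$ is given by one of the following three lines. To each line we attach a solution $Y$ of $Y''=N^2PY$.
\begin{equation}\label{models}
\begin{array}{llll}
\text{edge:}&P=1,&H=|\re\xi|,&Y=\cosh N\xi;\\[2pt]
\text{tip:}&P=\xi,&H=-\frac23\re\xi^{3/2}\ \ (|\arg\xi|\le\pi),&Y=N^{1/6}\mathrm{Ai}(N^{2/3}\xi);\\[2pt]
\text{triple point:}&P=\xi,&H=\frac23|\re\xi^{3/2}|,&Y=N^{1/6}\mathrm{Bi}(N^{2/3}\xi).
\end{array}
\end{equation}
The properties of these models are collected in Lemma \ref{airy}.

The set $\Gamma$ contains no Jordan curve. Indeed, such a curve would bound a disc on which $|\omega_h||dz|^2$ is a flat metric with cone angles larger than $2\pi$. Its sides would be geodesics, and its interior angles would be positive multiples of $\pi$. This contradicts the Gauss-Bonnet formula.

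Fix a smooth Jordan domain $D\Supset\Omega$, relatively compact in the domain of $h$, whose boundary is transversal to $\Gamma$ and contains no zero of $\omega_h$. Then $\Gamma\cap\overline D$ is a finite forest. We cover it by the following charts.
\begin{itemize}
\item For each zero $v$ of $\omega_h$ in $D$, take a small disc $V_v=\{|\xi_v|<2r_0\}$ in its coordinate $\xi_v$.
\item For each edge $e$, a primitive $\xi_e$ of $\sqrt{\omega_h}$ maps the compact arc $e\setminus\bigcup_v\{|\xi_v|<r_0\}$ onto a segment of the imaginary axis containing $0$. Take the preimage $V_e$ of a thin rectangle around this segment.
\end{itemize}
We can arrange that two charts meet only if they are $V_v$ and $V_e$ with $v$ an end of $e$, and that $V_v\cap V_e$ is then connected. The intersection graph of the charts is a forest, and the components of $V=\bigcup_jV_j$ are simply connected. The sign $s$ and the function $H$ are defined in all of $V$. We denote by $Y_j$ the model attached to $V_j$. In this section we shrink the charts slightly, a finite number of times, without changing the notation.

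\begin{lemma}\label{weld}
There is a holomorphic function $y$ in $V$ such that $y=c_j\,\zeta_j^*Y_j$ in each $V_j$. Here $\zeta_j=\xi_j+O(1/N)$, and $|c_j|>0$ is independent of $N$.
\end{lemma}

\begin{proof}
Let $v$ be an end of $e$. By Lemma \ref{airy} d) there is a holomorphic function $\xi_{ve}=\xi_e+O(1/N)$, on the part of $V_e$ where $|\xi_v|<3r_0$, such that $\xi_v^*Y_v=c_{ve}\,\xi_{ve}^*Y_e$, with $|c_{ve}|>0$ independent of $N$. Using fixed cut-off functions, define a smooth map $\hat\xi_e$ on $V_e$ which equals $\xi_{ve}$ on $V_v\cap V_e$, for each end $v$, and which is within $C/N$ of $\xi_e$ in $C^1$. Put $\hat\xi_v=\xi_v$.

The formula $\nu=\partial_{\bar z}\hat\xi_j/\partial_z\hat\xi_j$ in $V_j$ is consistent, since $\nu=0$ on the overlaps, and $|\nu|\le C/N$. Extend $\nu$ by zero and let $\Lambda$ be given by \eqref{MRMT}. The functions $\zeta_j=\hat\xi_j\circ\Lambda^{-1}$ are holomorphic and $\zeta_j=\xi_j+O(1/N)$. On an overlap we have $\zeta_e=\xi_{ve}\circ\xi_v^{-1}\circ\zeta_v$, and hence $\zeta_v^*Y_v=\pm c_{ve}\,\zeta_e^*Y_e$. Since the intersection graph is a forest, we can choose the constants $c_j$ so that the functions $c_j\zeta_j^*Y_j$ agree.
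\end{proof}

By \eqref{liouville}, $y''=Qy$ with $Q=O(N^2)$ in $V$. By Lemma \ref{airy}, $y$ has at most $CN$ zeros. They are simple and at mutual distances at least $c/N$. If $\ell$ denotes the distance to these zeros, then
\begin{equation}\label{size}
c\min(1,N^{5/6}\ell)\le|y|\,e^{-NH}\le CN^{1/6}\quad\text{in }V,
\end{equation}
\begin{equation}\label{logder}
|y'/y|\le C(N+1/\ell)\ \text{ in }V,\qquad s\,y'/y=Np+O(1)\ \text{ in }V\setminus\Gamma .
\end{equation}

\subsection{Prescribing the forces}

Fix Jordan domains $\Omega\Subset D_1\Subset D_2\Subset D_3\Subset D$, and let $Z$ be the set of zeros of $y$ in $D_2$.

\begin{lemma}\label{linear}
For each $a\in Z$ there is a holomorphic function $y_a$ in $V$, with $|y_a|\le CN^{2/3}e^{NH}$, such that $y_a''-Qy_a$ equals $2y'(a)$ at $a$ and vanishes at the other zeros of $y$.
\end{lemma}

\begin{proof}
Let $g=2y/(z-a)$. By \eqref{size} and the maximum principle in $B(a,1/N)$, we have $|g|\le CN^{7/6}e^{NH}$. By \eqref{liouville} and Lemma \ref{airy} e), in each $V_j$ there is a solution of
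\[
\eta_j''-Q\eta_j=g,\qquad|\eta_j|\le CN^{1/2}e^{NH}.
\]

To glue these solutions we use the operator $LX=Xy'-\frac12X'y$, which is the derivative of $(\id+tX)^*y$ at $t=0$. A direct computation gives
\begin{equation}\label{LX}
(LX)''-Q\,LX=\big(XQ'+2X'Q-\tfrac12X'''\big)\,y .
\end{equation}
On $V_v\cap V_e$ the difference $\eta_v-\eta_e$ solves the homogeneous equation. Therefore
\[
\eta_v-\eta_e=c_e\,\zeta_e^*\big(\alpha_{ve}\cosh N\xi+\beta_{ve}\sinh N\xi\big)=\alpha_{ve}\,y+LX_{ve},\qquad X_{ve}=\frac{\beta_{ve}}{N\zeta_e'} .
\]
Evaluating where $\zeta_e$ is imaginary, we find $|\alpha_{ve}|+|\beta_{ve}|\le CN^{1/2}$.

By Lemma \ref{cousin}, with $A=\bigcup V_v$ and $B=\bigcup V_e$, we can write $X_{ve}=X_v-X_e$ with $X_j=O(N^{-1/2})$ in $V_j$. Since the intersection graph is a forest, we can also write $\alpha_{ve}=\alpha_v-\alpha_e$ with $|\alpha_j|\le CN^{1/2}$. The functions $\eta_j-LX_j-\alpha_jy$ then agree on the overlaps and define $y_a$.

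The bound on $y_a$ follows from \eqref{size} and from the Cauchy estimate $|y'|\le CN^{7/6}e^{NH}$. By \eqref{LX}, $y_a''-Qy_a$ equals $g$ at the zeros of $y$.
\end{proof}

For $\tau\in\C^Z$ we write $|\tau|=\max_a|\tau_a|$ and set
\[
y_\tau=y+\dot y,\qquad\dot y=\sum_{a\in Z}s(a)\,\tau_a\,y_a .
\]

\begin{lemma}\label{family}
Let $|\tau|\le N^{-3}$. The zeros of $y_\tau$ are simple and satisfy the same bounds on number and separation as those of $y$, and \eqref{logder} holds for $y_\tau$. For each $b\in Z$ there is a zero $b_\tau$ of $y_\tau$, holomorphic in $\tau$, with $|b_\tau-b|\le CN^{5/6}|\tau|$. The force of $y_\tau^s$ at $b_\tau$ is
\[
\tau_b+O(N^{14/3}|\tau|^2).
\]
\end{lemma}

\begin{proof}
We have $|\dot y|\le CN^{5/3}|\tau|e^{NH}$. Take disjoint discs of radius $c/N$, with $c$ small, around the zeros of $y$. Outside them \eqref{size} gives $|\dot y/y|\le CN^{11/6}|\tau|=o(1)$. By Rouch\'e's theorem $y_\tau$ has exactly one zero in each disc and no other zero. The bound on $|b_\tau-b|$ follows from \eqref{size}.

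Cauchy's estimate for $\log(1+\dot y/y)$ gives \eqref{logder} for $y_\tau$ outside the doubled discs. Inside them we apply the maximum principle to $y_\tau'/y_\tau-1/(z-b_\tau)$.

Now fix $b\in Z$, and divide $y$ and $\dot y$ by $e^{NH(b)}$. In the disc around $b$ we have
\[
|y'(b)|\ge cN^{5/6},\qquad|y''|\le CN^{13/6},\qquad|\dot y^{(k)}|\le CN^{5/3+k}|\tau| .
\]
Since $y_\tau(b_\tau)=0$ and $y''=Qy$, Lemma \ref{linear} gives
\[
y_\tau''(b_\tau)=(\dot y''-Q\dot y)(b_\tau)=2s\tau_b\,y'(b)+O\big(N^{14/3}|\tau|\,|b_\tau-b|\big).
\]
Also $y_\tau'(b_\tau)=y'(b)\big(1+O(N^{13/6}|\tau|)\big)$. The force of $y_\tau^s$ is $s\,y_\tau''/(2y_\tau')$ at $b_\tau$, and the result follows.
\end{proof}

\section{Third step: equilibria in the whole domain}

We now match the functions $y_\tau^s$ on the components of $V$ with one meromorphic function. The mechanism is that a change of variable $\id+X$ changes $\log y_\tau^s$ by $NpX$ at leading order, for both signs $s$. The terms which depend on $s$ are smaller by a factor $N$. Expanding a change of variable in powers of $1/N$ is a classical device in the study of turning points \cite{Ol}. Here each term is found by solving a Cousin problem.

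\begin{lemma}\label{match}
Let $k\ge0$ be an integer and $D'\Subset D$. For $|\tau|\le N^{-3}$ there are functions $\Phi=\id+O(1/N)$ and $M=O(N^{-k})$ in $V\cap D'$, and a meromorphic function $w$, such that
\begin{equation}\label{w}
w=s\,(\log\Phi^*y_\tau)'+M'\ \text{ in }V\cap D',\qquad w=Np+O(1)\ \text{ in }D'\setminus\Gamma .
\end{equation}
They depend holomorphically on $\tau$, and the bounds are uniform in $\tau$.
\end{lemma}

\begin{proof}
We argue by induction on $k$. We use Lemma \ref{cousin} for the covering by $V$ and the complement of $\Gamma$, and write the resulting decomposition as $g=g^{in}-g^{out}$. At each use we pass to a slightly smaller Jordan domain containing $\overline{D'}$.

For $k=0$ take $\Phi=\id$. By Lemma \ref{family}, $g=sy_\tau'/y_\tau-Np$ is $O(1)$ in $V\setminus\Gamma$. Define $w=sy_\tau'/y_\tau-g^{in}$ in $V$, and $w=Np-g^{out}$ outside $\Gamma$. The components of the intersection of $V$ with a Jordan domain are simply connected. So $-g^{in}$ has a primitive $M=O(1)$, normalized to vanish at fixed base points.

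Assume the result for $k$. Since $p$ has no zero outside $\Gamma$, the function $g=M/p$ is $O(N^{-k})$ in $V\setminus\Gamma$. Put
\[
X=g^{in}/N,\qquad\tilde\Phi=\Phi+X .
\]
In $V\setminus\Gamma$, by \eqref{logder} and since $\Phi$ and $\tilde\Phi$ are within $C/N$ of the identity,
\[
s\log\frac{\tilde\Phi^*y_\tau}{\Phi^*y_\tau}=s\int_{\Phi}^{\Phi+X}\frac{y_\tau'}{y_\tau}-\frac s2\log\Big(1+\frac{X'}{\Phi'}\Big)=NpX+R,\qquad R=O(N^{-k-1}).
\]
Moreover $NpX=pg^{in}=M+pg^{out}$. Hence
\[
s\,(\log\tilde\Phi^*y_\tau)'-(R^{in})'=w+\big(pg^{out}-R^{out}\big)'\quad\text{in }V\setminus\Gamma .
\]
The left side is meromorphic in $V$, and the right side is $Np+O(1)$ outside $\Gamma$. Together they define a function $\tilde w$ which satisfies \eqref{w} with $\tilde\Phi$ and $\tilde M=-R^{in}=O(N^{-k-1})$. All the operations preserve holomorphic dependence on $\tau$.
\end{proof}

\begin{proposition}\label{flexible}
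For $N$ large there are configurations $\phi_\lambda$ in $D_3$, which depend continuously on $\lambda\in\C^Z$ with $|\lambda|\le\frac14N^{-5}$, and which have the following properties uniformly in $\lambda$. We write $w=\phi_\lambda'/\phi_\lambda$.
\begin{itemize}
\item[i)] There are at most $CN$ vortices, at mutual distances at least $c/N$. If $\ell$ is the distance to them, then $|w|\le C(N+1/\ell)$ in $D_2$.
\item[ii)] To each $b\in Z$ corresponds a vortex $a_b(\lambda)$, with $|a_b(\lambda)-a_b(0)|\le CN^{-3}$, at which the force is exactly $\lambda_b$. Every vortex in $D_1$ is of this form.
\item[iii)] As $N\to\infty$, $w/N\to p$ locally uniformly in $D_3\setminus\Gamma$ and in $L^q(D_2)$ for $q<2$. Moreover \eqref{conv2} holds in $D_2$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma \ref{match} with $k=6$ and $D'\Supset D_3$. The poles of $w$ are simple, with residues $\pm1$, and $D_3$ is simply connected. So $\phi=\exp\int w$ is a configuration in $D_3$. We normalize it to be $1$ at a fixed point outside $\Gamma$. Property i) follows from Lemma \ref{family} and \eqref{w}.

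For $b\in Z$ let $a_b=\Phi^{-1}(b_\tau)=b+O(1/N)$. These points include all the vortices in $D_1$. They are holomorphic in $|\tau|\le N^{-3}$. By the Schwarz lemma they move by at most $CN^{-3}$ as $\tau$ varies in $\{|\tau|\le N^{-5}\}$. On this smaller polydisc, \eqref{forcerule} and Lemma \ref{family} show that the force at $a_b$ is
\[
F_b(\tau)=\Phi'(a_b)\big(\tau_b+O(N^{14/3}|\tau|^2)\big)+M'(a_b)=\tau_b+O(N^{-16/3}).
\]
By Cauchy's estimate along complex lines, the differential of $F-\id$ has norm $O(N^{-1/3})$ on $\{|\tau|\le\frac12N^{-5}\}$, for the maximum norm on $\C^Z$. By the contraction principle, the equation $F(\tau)=\lambda$ has there a unique solution, continuous in $\lambda$, for $|\lambda|\le\frac14N^{-5}$. This defines $\phi_\lambda$ and proves ii).

The local uniform convergence in iii) is part of \eqref{w}. Outside the discs of radius $1/N$ around the vortices, $w/N$ is bounded. These discs contribute at most $CN\cdot N^{-2}$ to $\int|w/N|^q$. This gives the convergence in $L^q$, and therefore $\frac{2\pi}N\sum d_i\delta_{a_i}\rightharpoonup\mu$. The vortices of degrees $1$ and $-1$ accumulate only on $\supp\mu^+$ and $\supp\mu^-$ respectively. These two sets are disjoint, so \eqref{conv2} follows.
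\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPV}]
One implication is Proposition \ref{nec}. If $h$ is simple and defined near $\overline\Omega$, the configuration $\phi_0$ of Proposition \ref{flexible} is an equilibrium in $\Omega$. After multiplication by a constant it satisfies \eqref{conv1} and \eqref{conv2}. The general case follows from Proposition \ref{density} and a diagonal argument.
\end{proof}

\section{Fourth step: from point vortices to the Ginzburg-Landau equation}

Let $N=N_\e\le\e^{-1/6}$. Since $\e\le N^{-6}$, Proposition \ref{flexible} allows us to prescribe any forces with $|\lambda|\le\e$. We use the notation
\[
S(u)=\Delta u+\e^{-2}(1-|u|^2)u .
\]

Fix a domain $\Omega'$ with $\Omega\Subset\Omega'\Subset D_1$. Let $r=c_1/N$, with $c_1$ so small that the vortices are $10r$ apart. Let $I$ be the set of $b\in Z$ such that $\dist(a_b(0),\Omega')<4r$, and let
\[
G=\Omega'\cup\bigcup_{i\in I}B(a_i(0),4r).
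\]
We take $|\lambda_i|\le\e$ for $i\in I$, and $\lambda_b=0$ for $b\notin I$. The open set $G$ does not depend on $\lambda$. It contains the discs $B(a_i,3r)$, where $a_i=a_i(\lambda)$ and $i\in I$, and the other vortices are at distance at least $3r$ from it. Lebesgue norms are taken over $G$ unless otherwise indicated. All estimates are uniform in $\lambda$.

\subsection{The approximate solution}

Write $\phi_\lambda/|\phi_\lambda|=e^{i\Theta}$, so that $\Theta$ is locally harmonic and $|\nabla\Theta|=|w|$. In $B(a_i,3r)$ put
\[
t=|z-a_i|,\qquad\Theta=d_i\arg(z-a_i)+\vartheta,\qquad m=|\nabla\Theta|^2-t^{-2}.
\]
By Proposition \ref{flexible} and the maximum principle, $|D^k\vartheta|\le CN^k$ for $k\ge1$. Also $|\nabla\vartheta(a_i)|=|\lambda_i|\le\e$. Hence
\begin{equation}\label{m}
|\nabla\vartheta|\le CN^2(t+\e),\qquad|m|\le CN^2(1+\e/t),\qquad|D^km|\le CN^2t^{-k}\ \text{ for }t\ge\e .
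\end{equation}

Let $U(x)=f(|x|)x/|x|$ be the vortex of degree one, recalled in the Appendix. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We define $u_0=\rho e^{i\Theta}$, where
\[
\rho=f(t/\e)-\tfrac{\e^2}2\chi(t/\e)\,m\ \text{ in }B(a_i,r),\qquad\rho=1-\tfrac{\e^2}2|\nabla\Theta|^2\ \text{ outside }\bigcup_{i\in I}B(a_i,2r).
\]
For $r<t<2r$ we interpolate between the two formulas with a cut-off at scale $r$. By \eqref{profile} they differ there by $O(\e^4N^4)$.

Let $U_i=f(t/\e)\exp i\big(d_i\arg(z-a_i)+\vartheta(a_i)\big)$. For each fixed $R$, \eqref{m} gives
\begin{equation}\label{core}
\e^k|D^k(u_0-U_i)|\le C\e^2N^2\quad\text{in }B(a_i,R\e),\quad k=0,1,2 .
\end{equation}

\begin{lemma}\label{error}
We have $\|S(u_0)\|_{11/10}\le C\e^{4/3}$.
\end{lemma}

\begin{proof}
We start from
\[
e^{-i\Theta}S(u_0)=\Delta\rho+\rho\big(\e^{-2}(1-\rho^2)-|\nabla\Theta|^2\big)+2i\nabla\rho\cdot\nabla\Theta .
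\]
Outside the discs $B(a_i,r)$, each of the three terms is $O(\e^2N^4)$. In $B(a_i,r)$ write $\rho=f+\rho_1$, with $f=f(t/\e)$. By the equation of $f$, the expression becomes
\[
\Delta\rho_1-\rho_1|\nabla\Theta|^2+m\Big(\chi\,\frac{3f^2-1}2-f\Big)+O(\e^{-2}\rho_1^2)+2i\big(\nabla f\cdot\nabla\vartheta+\nabla\rho_1\cdot\nabla\Theta\big).
\]
By \eqref{m} and \eqref{profile}, each term is $O\big(\e^2N^2(t+\e)^{-2}\big)$. There are at most $CN$ discs, so
\[
\|S(u_0)\|_{11/10}\le C\e^2N^2\big(N^2+N^{10/11}\e^{-2/11}\big)\le C\e^{4/3}.\qedhere
\]
\end{proof}

\subsection{Coercivity, uniformly in the number of vortices}

For $v\in H^1_0(G,\C)$ let
\[
\Q(v)=\int_G|\nabla v|^2-\e^{-2}(1-|u_0|^2)|v|^2+2\e^{-2}\langle u_0,v\rangle^2 .
\]
Where $u_0\ne0$, write $v=u_0\psi$ and $\psi=\psi_1+i\psi_2$. Expanding $|\nabla v|^2$, we find that the integrand of $\Q$ equals
\begin{equation}\label{identity}
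e(\psi)+\dive\big(|\psi|^2\rho\nabla\rho-2\rho^2\psi_1\psi_2\nabla\Theta\big)-\langle S(u_0),u_0\rangle|\psi|^2+2\langle S(u_0),iu_0\rangle\psi_1\psi_2,
\end{equation}
where
\[
e(\psi)=\rho^2|\nabla\psi|^2+4\rho^2\psi_1\nabla\Theta\cdot\nabla\psi_2+2\e^{-2}\rho^4\psi_1^2 .
\]
Wherever $|1-\rho|$ and $\e|\nabla\Theta|$ are at most $1/10$, we have
\begin{equation}\label{outer}
e(\psi)\ge\tfrac12\big(|\nabla\psi|^2+\e^{-2}\psi_1^2\big).
\end{equation}

Fix $R$ so large that Lemma \ref{local} applies and that \eqref{outer} holds in $G_0=G\setminus\bigcup_{i\in I}B_i$, where $B_i=B(a_i,R\e)$. Define
\[
\|v\|_{(i)}^2=\int_{B_i}|\nabla v|^2+\frac{|v|^2}{\e^2},\qquad
\|v\|_*^2=\int_{G_0}\Big(|\nabla\psi|^2+\frac{\psi_1^2}{\e^2}\Big)+\sum_{i\in I}\min_{\alpha\in\R}\|v-i\alpha u_0\|_{(i)}^2 .
\]
With $\chi_0$ as in Lemma \ref{local}, let $\Xi_{ik}=\chi_0(t/\e)\,\partial_kU_i$ for $i\in I$ and $k=1,2$. Let $\mathcal H_\lambda$ be the subspace of $H^1_0(G,\C)$ defined by the conditions $\int\langle v,\Xi_{ik}\rangle=0$.

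\begin{lemma}\label{coercive}
For every $q<\infty$ and $v\in H^1_0(G,\C)$,
\begin{equation}\label{sobolev}
\|v\|_q+\e^{-1}\|\langle u_0,v\rangle\|_2+\e\|\nabla v\|_2\le C_q\|v\|_* .
\end{equation}
For $\e$ small and $v\in\mathcal H_\lambda$, we have $\Q(v)\ge c\|v\|_*^2$.
\end{lemma}

\begin{proof}
Let $\alpha_i$ attain the minimum in the definition of $\|v\|_*$, and put $v_i=v-i\alpha_iu_0$ in $B_i$. Let $\eta$ be a cut-off at scale $\e$, equal to $0$ for $t\le R\e/2$ and to $1$ for $t\ge R\e$. Define $\hat\psi=\psi$ in $G_0$ and $\hat\psi=i\alpha_i+\eta v_i/u_0$ in $B_i$. Then $\hat\psi\in H^1_0(G)$ and
\[
v=u_0\hat\psi+\sum_i(1-\eta)v_i .
\]
Both $\hat\psi$ and the last sum have gradients bounded in $L^2$ by $C\|v\|_*$. The Sobolev inequality in $H^1_0(D_1)$ and the bound $|\nabla u_0|\le C/\e$ control the first and third terms of \eqref{sobolev}. For the second, note that $\langle u_0,v\rangle$ equals $\rho^2\psi_1$ in $G_0$ and $\langle u_0,v_i\rangle$ in $B_i$.

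Let $\tilde v_i\in H^1(B(0,R))$ be obtained from $v$ by the dilation, change of phase and, if $d_i=-1$, conjugation which turn $U_i$ into $U$. Integrating \eqref{identity} over $G_0$ and using \eqref{core}, we get
\[
\Q(v)=\sum_i\Q_R(\tilde v_i)+\int_{G_0}e(\psi)+O\Big(\e^2N^2\sum_i\|v\|_{(i)}^2+\int_{G_0}|S(u_0)||v|^2\Big),
\]
where $\Q_R$ is the form of Lemma \ref{local}. By that lemma, \eqref{outer} and \eqref{core}, the first two terms are at least $c\|v\|_*^2-C\e^2N^2\sum_i\|v\|_{(i)}^2$.

It remains to bound the errors. The discs $B_i$ have total area at most $CN\e^2$. Hence \eqref{sobolev} with $q=4$ gives
\[
\sum_i\|v\|_{(i)}^2\le C\|v\|_*^2+C\e^{-2}\sum_i\int_{B_i}|v|^2\le C\e^{-1}N^{1/2}\|v\|_*^2 .
\]
Also $\int|S(u_0)||v|^2\le\|S(u_0)\|_{11/10}\|v\|_{22}^2$. The errors are therefore $O(\e N^{5/2}+\e^{4/3})\|v\|_*^2$, which is $o(1)\|v\|_*^2$.
\end{proof}

\subsection{The exact solution}

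\begin{lemma}\label{exact}
For $\e$ small there are $\lambda$ and $v\in H^1_0(G,\C)$, with $\|v\|_*\le C\e^{4/3}$, such that $u=u_0+v$ solves \eqref{GL} in $G$.
\end{lemma}

\begin{proof}
1) For each $\lambda$ we look for $v\in\mathcal H_\lambda$ such that, for all $\varphi\in\mathcal H_\lambda$,
\[
\Q(v,\varphi)=\int\langle S(u_0),\varphi\rangle-\e^{-2}\int\big\langle|v|^2u_0+2\langle u_0,v\rangle v+|v|^2v,\ \varphi\big\rangle ,
\]
where $\Q(\cdot,\cdot)$ is the bilinear form of $\Q$. By \eqref{sobolev} and Lemma \ref{error}, the first term on the right has norm at most $C\e^{4/3}$ for $\|\cdot\|_*$. By \eqref{sobolev}, the terms which are quadratic and cubic in $v$ come from multilinear forms of norms at most $C\e^{-1}$ and $C\e^{-2}$.

By Lemma \ref{coercive} and the contraction principle, there is a unique solution with $\|v\|_*\le\e^{7/6}$, and it satisfies $\|v\|_*\le C\e^{4/3}$. For fixed $\e$, the functions $u_0$ and $\Xi_{ik}$ depend continuously on $\lambda$. By uniqueness and the compactness of the Sobolev embeddings, so does $v$ in $H^1_0(G)$. The function $u=u_0+v$ is smooth in $G$ and satisfies
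\[
S(u)=\sum_{i,k}c_{ik}\,\Xi_{ik}
\]
for some real numbers $c_{ik}$.

2) The stress-energy tensor
\[
T_{kl}(u)=\langle\partial_ku,\partial_lu\rangle-\Big(\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\e^2}\Big)\delta_{kl}
\]
satisfies $\sum_l\partial_lT_{kl}=\langle S(u),\partial_ku\rangle$. Let $\eta_i$ be a radial cut-off, equal to $1$ in $B(a_i,r)$ and supported in $B(a_i,2r)$, with $|\nabla\eta_i|\le CN$. Then
\[
-\Big(\int T(u)\nabla\eta_i\Big)_k=\sum_lc_{il}\int\langle\Xi_{il},\partial_ku\rangle .
\]
We have $|\int\langle\Xi_{il},\partial_kv\rangle|\le C\e^{-1}\|v\|_2\to0$. Together with \eqref{core}, this shows that the matrix on the right tends to a positive multiple of the identity. It is therefore enough to choose $\lambda$ so that $\int T(u)\nabla\eta_i=0$ for all $i\in I$.

3) The tensor $T(e^{i\Theta})=\nabla\Theta\otimes\nabla\Theta-\frac12|\nabla\Theta|^2\mathrm{Id}$ is divergence-free away from the vortices. Its flux through a small circle around $a_i$ is $2\pi d_i\nabla^\perp\vartheta(a_i)=-2\pi d_i\overline{\lambda_i}$, where we identify $\R^2$ with $\C$. Hence
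\[
\int T(e^{i\Theta})\nabla\eta_i=2\pi d_i\overline{\lambda_i}.
\]
The annulus $A=\{r<t<2r\}$ has area at most $CN^{-2}$, and on it
\[
\|\nabla\Theta\|_{L^2(A)}\le C,\qquad\|\nabla(u_0-e^{i\Theta})\|_{L^2(A)}\le C\e^2N^2,
\]
\[
\|\nabla v\|_{L^2(A)}\le C\|v\|_*+CN\|v\|_{L^2(A)}\le CN^{1/2}\e^{4/3},\qquad\e^{-2}\int_A(1-|u|^2)^2\le C\e^2N^2 .
\]
Here we used \eqref{sobolev} with $q=4$. It follows that
\[
\Big|\int T(u)\nabla\eta_i-2\pi d_i\overline{\lambda_i}\Big|\le C\big(N^{3/2}\e^{4/3}+N^3\e^2\big)\le C\e^{13/12}.
\]
The equations $\int T(u)\nabla\eta_i=0$ thus take the form $\lambda=K(\lambda)$, with $K$ continuous and $|K(\lambda)|\le C\e^{13/12}\le\e$. Brouwer's theorem gives a solution in the polydisc $\{|\lambda|\le\e\}\subset\C^I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGL}]
Assume first that $h$ is simple and defined near $\overline\Omega$, and let $u$ be given by Lemma \ref{exact}. Since $|u_0|\le1$ near $\partial G$, the function $u-u/\max(1,|u|)$ belongs to $H^1_0(G)$. Using it as a test function in \eqref{GL}, we get $|u|\le1$.

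By interior estimates, $|D^ku|\le C\e^{-k}$ near $\overline\Omega$ for $k\le2$. The same bounds hold for $u_0$. Since $\|v\|_2=o(\e)$, interpolation on discs of radius $\e$ gives $|v|+\e|\nabla v|\to0$ uniformly near $\overline\Omega$. Now $|u_0|\ge c\min(1,\ell/\e)$ and $f'(0)>0$. By \eqref{core}, $u$ has therefore exactly one zero within $o(\e)$ of each $a_i$ near $\overline\Omega$. This zero has degree $d_i$, and there is no other.

By \eqref{sobolev}, the functions $\nabla u-\nabla u_0$, $j(u)-j(u_0)$ and $\e^{-1}(|u|^2-|u_0|^2)$ tend to $0$ in $L^2$. So it suffices to compute the current and the energy of $u_0$. We have $j(u_0)=\rho^2\nabla^\perp\log|\phi_\lambda|$, where $\rho$ is bounded and tends to $1$ outside $\Gamma$. Proposition \ref{flexible} iii) then gives 1).

Each disc $B(a_i,r)$ carries the energy $\pi\log(r/\e)+O(1)=\pi|\log\e|+O(\log N)$. Outside these discs $|w|\le CN$. By dominated convergence, the energy in that part of $\Omega$ is $\frac12N^2\int_\Omega|\nabla h|^2+o(N^2)$. With \eqref{conv2}, we obtain 2) and 3) up to the contribution of the vortices which accumulate on $\partial\Omega$. This contribution is at most $|\mu|(\partial\Omega)$ in 2) and $N|\log\e|\,|\mu|(\partial\Omega)$ in 3).

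For a general $h$, take the functions $h_k$ of Proposition \ref{density}. Since $h\in H^1(\Omega)$ and $\mu$ is finite, the two inequalities in that proposition imply that $\nabla h_k\to\nabla h$ in $L^2(\Omega)$, that $(\Delta h_k)^\pm\rightharpoonup\mu^\pm$ in $C(\overline\Omega)^*$, and that $|\Delta h_k|(\partial\Omega)\to0$. The condition $N_\e\le\e^{-1/6}$ does not depend on $k$. We conclude by applying the above to $h_{k(\e)}$, where $k(\e)\to\infty$ slowly enough.
\end{proof}

\section{An obstruction in multiply connected domains}

Let $\phi=\phi_N$ be as in Theorem \ref{thmObs}. By Proposition \ref{nec}, $h$ is admissible. Condition \eqref{conv2} leaves room for $o(N)$ poles away from $\supp\mu^-$. We first show that there are none.

\begin{lemma}\label{nopoles}
If $z_0\notin\supp\mu^-$ and $\omega_h'(z_0)\ne0$, then for $N$ large $\phi$ has no pole in a fixed neighborhood of $z_0$.
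\end{lemma}

\begin{proof}
Choose $B=B(z_0,4r_0)\Subset\Omega\setminus\supp\mu^-$ on which $|\omega_h'-\omega_h'(z_0)|\le\frac14|\omega_h'(z_0)|$. The number $n$ of poles in $B$ is $o(N)$.

At a pole $b$ we have $\phi'/\phi=-x^{-1}+w_1x+w_2x^2+\cdots$, with $x=z-b$. So $\phi''/\phi=2x^{-2}-w_1+O(x^2)$ has no term in $x$. By \eqref{Q0} this means that
\begin{equation}\label{locus}
Q_N'(b)=\sum_{b'\ne b}\frac4{(b-b')^3},
\end{equation}
where $b'$ runs over the poles in $B$.

Suppose that there is a pole $b_0$ in $B(z_0,r_0)$, and let $n(t)$ be the number of poles in $B(b_0,t)$. Let $t$ be the largest number of the form $2^{-k}r_0$, $k\ge0$, such that $n(t/2)\ge n(t)/8$. Then $n(t)\le n\,(t/r_0)^3$.

Apply the weak type inequality for the maximal function to the counting measure of the distances $|b-b_0|<t$. It gives a radius $t'\in(t/2,3t/4)$ with the following property. Among the poles in $B(b_0,t)$, the $j$-th nearest to the circle $\partial B(b_0,t')$ is at distance at least $cjt/n(t)$ from it.

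Sum \eqref{locus} over the poles $b\in B(b_0,t')$. The pairs inside this disc cancel. Since $Q_N'/N^2\to\omega_h'$, we obtain
\[
cN^2n(t)\le C\,\frac{n(t)^3}{t^3}\sum_{j,k\ge1}\frac1{(j+k)^3}+C\,\frac{n(t)\,n}{t^3}\le Cn^2\,n(t).
\]
This contradicts $n=o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmObs}]
By Theorem \ref{structure}, $h$ is constant on $\gamma$. Multiplying $\phi$ by a constant, we may assume that $h=0$ there. In an annular neighborhood of $\gamma$, the function $\sqrt{\omega_h}$ is single-valued, $h=|\re\int\sqrt{\omega_h}|$, and $\oint_\gamma\sqrt{\omega_h}\,dz=iL$ with $L\in\R\setminus\{0\}$. By Lemma \ref{nopoles}, $\phi$ is holomorphic in a fixed neighborhood of $\gamma\cup\gamma'$.

Since the forces vanish, $\phi^2$ has no residue at its poles. This remark goes back to Burchnall and Chaundy \cite{BC}. Near $\gamma'$ the functions $N^{-1}\log|\phi|$ are subharmonic and converge to $h<0$. By Hartogs' lemma,
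\begin{equation}\label{small}
\Big|\oint_\gamma\phi^2dz\Big|=\Big|\oint_{\gamma'}\phi^2dz\Big|\le e^{-cN}.
\end{equation}

Near $\gamma$ we have $\phi''=N^2\omega_N\phi$, where $\omega_N\to\omega_h$ uniformly by \eqref{Q0}. On the universal cover of the annulus, use the coordinate $\zeta=\int\sqrt{\omega_N}\,dz$, with base point on $\gamma$. Its period $\Pi_N$ tends to $iL$. Fix a thin rectangle around $[-2iL,2iL]$. By \eqref{liouville}, $\tilde\phi=\omega_N^{1/4}\phi$ solves there $\tilde\phi_{\zeta\zeta}=(N^2+O(1))\tilde\phi$. The Liouville-Green approximation \cite[Chapter 6]{Ol} gives, uniformly in the rectangle,
\[
\tilde\phi=\alpha\,e^{N\zeta}\big(1+O(1/N)\big)+\beta\,e^{-N\zeta}\big(1+O(1/N)\big).
\]

By \eqref{conv1}, both $\log|\alpha|$ and $\log|\beta|$ are $o(N)$. After translating $\zeta$ by $o(1)$ we may assume that $\alpha=\beta$. The function $|\tilde\phi|$ has period $\Pi_N$. Comparing its values where $\re\zeta$ is a fixed positive number, we get $N\re\Pi_N\to0$. So $e^{\pm N\zeta}$ is bounded on the segment $[0,\Pi_N]$, which projects to a loop homologous to $\gamma$. Therefore
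\[
\oint_\gamma\phi^2dz=\alpha^2\int_0^{\Pi_N}\big(e^{2N\zeta}+2+e^{-2N\zeta}+O(1/N)\big)\frac{d\zeta}{\omega_N}
=2\alpha^2\Big(\oint_\gamma\frac{dz}{\sqrt{\omega_h}}+o(1)\Big),
\]
where the oscillating terms were integrated by parts. Since $|\alpha|=e^{o(N)}$, \eqref{small} implies \eqref{hidden}.
\end{proof}

\section{Appendix: On the model solutions}

\subsection{The three local models}

\begin{lemma}\label{airy}
Let $(P,H,Y)$ be one of the models \eqref{models}. Let $\Sigma=\supp\Delta H$ and let $\ell$ be the distance to the zeros of $Y$. The following hold on bounded sets, for $N$ large.
\begin{itemize}
\item[a)] $Y$ has at most $CN$ zeros. They are simple and at mutual distances at least $c/N$.
\item[b)] $c\min(1,N^{5/6}\ell)\le|Y|e^{-NH}\le CN^{1/6}$ and $|Y'/Y|\le C(N+1/\ell)$.
\item[c)] $Y'/Y=2N\partial_\xi H+O(1)$ outside $\Sigma$.
\item[d)] Let $P=\xi$, and let $\xi_e=\pm\frac23\xi^{3/2}+i\alpha$, with $\alpha$ real, near a ray of $\Sigma\setminus\{0\}$. Then near this ray $Y=c_0\,\tilde\xi^*(\cosh N\cdot)$, where $\tilde\xi=\xi_e+O(1/N)$ and $|c_0|>0$ is independent of $N$.
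\item[e)] Let $B$ be a disc centered at $0$ if $P=\xi$, and a rectangle containing $0$ if $P=1$. If $g$ is holomorphic near $\overline B$ and $|g|\le e^{NH}$, then $\eta''-N^2P\eta=g$ has a solution in $B$ with $|\eta|\le CN^{-2/3}e^{NH}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $P=1$, a), b) and c) are elementary. For e) take $\eta=N^{-1}\int_0^\xi\sinh\big(N(\xi-t)\big)g(t)\,dt$.

Let $P=\xi$. Put $x=N^{2/3}\xi$, and let $A$ denote $\mathrm{Ai}$ or $\mathrm{Bi}$. We recall the following facts from \cite[Chapter 11]{Ol}. The zeros of $\mathrm{Ai}$ are negative, and
\[
\mathrm{Ai}(x)=\frac{e^{-\frac23x^{3/2}}}{2\sqrt\pi\,x^{1/4}}\big(1+O(|x|^{-3/2})\big)
\]
in closed subsectors of $\{|\arg x|<\pi\}$. The functions $A_k(x)=\mathrm{Ai}(e^{2\pi ik/3}x)$, $k=0,1,2$, and $\mathrm{Bi}$ are pairwise independent solutions of Airy's equation. Each $A_k$ decays in one of the three sectors cut out by $\{\re x^{3/2}=0\}$.

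A ray of $\Sigma$ separates the sectors of two functions $A_k$ and $A_l$, and $A$ is proportional to neither of them. So $A=A^++A^-$, where $A^+$ and $A^-$ are nonzero multiples of $A_k$ and $A_l$. In a sector around the ray put $\sigma=\frac12\log(A^+/A^-)$. Then $\sigma'$ is a nonzero constant divided by $A^+A^-$, because the Wronskian is constant. Hence
\begin{equation}\label{coshform}
A=c_0\,(\sigma')^{-1/2}\cosh\sigma,\qquad\sigma=\pm\tfrac23x^{3/2}+O(1),\qquad|\sigma'|\asymp|x|^{1/2}\quad(|x|\ge1).
\end{equation}
In closed sectors which avoid $\Sigma\setminus\{0\}$, we have $|A|\asymp|x|^{-1/4}e^{H(x)}$ for large $|x|$.

Write $\langle x\rangle=1+|x|$, and let $\ell_A$ be the distance to the zeros of $A$. These formulas show that the zeros near $x$ are at least $c\langle x\rangle^{-1/2}$ apart, that at most $C\langle x\rangle^{3/2}$ of them have modulus less than $|x|$, and that
\[
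|A|e^{-H}\asymp\langle x\rangle^{-1/4}\min\big(1,\langle x\rangle^{1/2}\ell_A\big),\qquad|A'/A|\le C\big(\langle x\rangle^{1/2}+1/\ell_A\big).
\]
Since $1\le\langle x\rangle\le CN^{2/3}$, this gives a) and b). It also shows that $\log|Y|-NH$ is harmonic and bounded on compact sets outside $\Sigma$, which gives c). For d), use \eqref{coshform} with $\tilde\xi=(\pm\sigma(N^{2/3}\xi)+2\pi ik)/N$ for a suitable integer $k$.

For e), regard the $A_k$ as functions of $\xi$, and put $\hat H=\frac23|\re\xi^{3/2}|$. We have $|A_k|\le Ce^{N\hat H}$ everywhere, and $|A_k|\le Ce^{-N\hat H}$ in the closed sector of $A_k$. The Wronskian $W_{kl}=A_kA_l'-A_k'A_l$ is a nonzero constant times $N^{2/3}$. The kernel
\[
K(\xi,t)=\big(A_l(\xi)A_k(t)-A_k(\xi)A_l(t)\big)/W_{kl}
\]
does not depend on the pair $k\ne l$. Choosing $k$ so that $\xi$ lies in the sector of $A_k$, we get $|K|\le CN^{-2/3}e^{N(\hat H(\xi)-\hat H(t))}$ for $t\in[0,\xi]$. So $\eta=\int_0^\xi K(\xi,t)g(t)\,dt$ is a solution with $|\eta|\le CN^{-2/3}e^{N\hat H}$. This settles the triple point.

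For the tip, let $r_0$ be the radius of $B$, and subtract $W_{01}^{-1}A_1\int_0^{r_0}A_0g$ from $\eta$. The bound persists where $H=\hat H$. In the remaining sector $|\arg\xi|\le\pi/3$ we now have
\[
\eta=\frac1{W_{01}}\Big(A_1(\xi)\int_{r_0}^\xi A_0g-A_0(\xi)\int_0^\xi A_1g\Big).
\]
There $|A_0|\le Ce^{NH}$ and $|A_1|\le Ce^{-NH}$. In the first integral, follow the real axis from $r_0$ to $|\xi|$ and then an arc of circle. Along this path $H\le H(\xi)$, and e) follows.
\end{proof}

\subsection{The vortex of degree one}

Let $U(x)=f(|x|)x/|x|$ be the radial solution of \eqref{GL} in $\R^2$ with $\e=1$. It is known \cite{CEQ,HH} that $0<f<1$ on $(0,\infty)$, that $f'(0)>0$, and that as $t\to\infty$
\begin{equation}\label{profile}
f(t)=1-\frac1{2t^2}+O(t^{-4}),\qquad f'(t)=O(t^{-3}),\qquad f''(t)=O(t^{-4}).
\end{equation}
We use the following nondegeneracy result.

\begin{thm}[del Pino, Felmer and Kowalczyk \cite{DFK}]\label{DFK}
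Let $v\in H^1_{loc}(\R^2,\C)$ be such that each of the three terms of
\[
b(v)=|\nabla v|^2-(1-f^2)|v|^2+2\langle U,v\rangle^2
\]
is integrable. Then $\int_{\R^2}b(v)\ge0$, with equality only if $v$ is a real linear combination of $\partial_1U$ and $\partial_2U$.
\end{thm}

Fix a smooth function $\chi_0\ge0$, equal to $1$ near $0$ and supported in $[0,1)$. Let $B_R=B(0,R)$ and
\[
\Q_R(v)=\int_{B_R}b(v)-\frac{f'(R)}{f(R)}\int_{\partial B_R}|v|^2 .
\]

\begin{lemma}\label{local}
For every large $R$ there is $c>0$ such that
\[
\Q_R(v)\ge c\min_{\alpha\in\R}\|v-i\alpha U\|^2_{H^1(B_R)}
\]
for all $v\in H^1(B_R,\C)$ with $\int\chi_0(|x|)\langle v,\partial_kU\rangle=0$, $k=1,2$.
\end{lemma}

\begin{proof}
The form $\Q_R$ is a compact perturbation of the squared $H^1$ norm. It suffices to show that, under the constraints, it is nonnegative and vanishes exactly on $\R\,iU$.

It is invariant under the rotations $v\mapsto e^{-i\beta}v(e^{i\beta}\cdot)$. Let $v^0=U\psi^0(|x|)$ be the average of $v$ over these rotations, and let $v^1=v-v^0$. Then $\Q_R(v)=\Q_R(v^0)+\Q_R(v^1)$, and both $v^0$ and $v^1$ satisfy the constraints. By \eqref{identity}, applied to $U$ with $\e=1$,
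\[
\Q_R(v^0)=\int_{B_R}f^2|\nabla\psi^0|^2+2f^4(\psi^0_1)^2 .
\]
This vanishes exactly when $v^0\in\R\,iU$. It remains to show that $\Q_R(v^1)>0$ if $v^1\ne0$ and $R$ is large.

Suppose not. Then there are $R_n\to\infty$ and nonzero $v_n=U\psi_n$ which satisfy the constraints, such that $\psi_n$ has mean zero on circles and $\Q_{R_n}(v_n)\le0$. Fix $R_0>1$ such that \eqref{outer} holds outside $B_{R_0}$. By \eqref{identity},
\begin{equation}\label{splitQ}
\Q_{R_n}(v_n)=\Q_{R_0}(v_n)+\int_{B_{R_n}\setminus B_{R_0}}e(\psi_n).
\end{equation}
Hence $v_n$ does not vanish identically in $B_{R_0}$, and we normalize $\|v_n\|_{L^2(B_{R_0})}=1$. By \eqref{splitQ} and \eqref{outer}, a subsequence converges weakly in $H^1_{loc}$ to some $v=U\psi\ne0$. This limit satisfies the constraints, and
\[
\Q_{R_0}(v)+\int_{|x|>R_0}e(\psi)\le0 .
\]

Since $\psi$ has mean zero on circles, $\int_{|x|>R_0}|\psi|^2/|x|^2\le\int_{|x|>R_0}|\nabla\psi|^2<\infty$. So Theorem \ref{DFK} applies to $v$. Moreover the boundary term in $\Q_R(v)$ tends to $0$ along a sequence $R\to\infty$, which gives $\int_{\R^2}b(v)\le0$. Thus $v$ is a combination of $\partial_1U$ and $\partial_2U$. The constraints then force $v=0$, a contradiction.
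\end{proof}

\end{document}
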